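# Asymptotics of the mod $p$ Betti numbers of Shimura varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We bound the homology with coefficients in $\mathbb F_p$ of Shimura varieties in $p$-adic congruence towers, in every degree below the middle one. The exponent is read off from the Lie algebra. For Siegel varieties and varieties of orthogonal type we reach the exponent of theta lifts, which gives the exact order of growth in a range of degrees. The upper bounds use no automorphic forms. They come from geometric Sen theory and a dimension count for pencils in the Lie algebra.

**Résumé.** Nous majorons l'homologie modulo $p$ des variétés de Shimura dans les tours de congruence $p$-adiques. Pour les variétés de Siegel et celles de type orthogonal, nous obtenons en certains degrés l'ordre de grandeur exact, qui est celui des séries thêta.

## 1. Introduction

Let $G$ be a semisimple group over a totally real field $F$, $\Gamma$ a congruence subgroup and $\mathfrak p$ a prime of $F$ above $p$. Write $S_m$ for the arithmetic variety attached to $\Gamma(\mathfrak p^m)$. We look for the smallest $\beta_i$ such that
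$$\dim H_i(S_m,\mathbb F_p)\ll \operatorname{vol}(S_m)^{\beta_i},\tag{1}$$
with a constant independent of $m$. The left side bounds both the usual Betti number and the number of generators of the $p$-torsion of $H_i(S_m,\mathbb Z)$.

We assume that $G$ is non-compact at only one real place and that its symmetric space is hermitian, of complex dimension $n$. The varieties need not be compact, and the types $E_6$ and $E_7$ are allowed. The main result is Theorem 3.8, which gives an explicit exponent for all $i<n$ and all but finitely many $\mathfrak p$. Here is what the method yields for two families considered by Cossutta [Co].

**Theorem 1.1.** *Let $\Gamma$ be the principal congruence subgroup of level $M$ of $\mathrm{Sp}_{2g}(\mathbb Z)$, and let $p\nmid M$ be large in terms of $g$. If $0\le 2r<g$ and $i<(r+1)(g-r)$, then*
$$\dim H_i(S_m,\mathbb F_p)\ll p^{2grm}\asymp \operatorname{vol}(S_m)^{\frac r{g+1/2}}.$$
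*If $r(r+3)<2g$ and $M$ is divisible by a large power of $2$, this is the exact order of growth in degree $i=r(2g-r+1)/2$.*

**Theorem 1.2.** *Let $G$ be the spin group of a quadratic form of signature $(n,2)$, $n\ge3$, at one real place and definite at the others. For all but finitely many $\mathfrak p$ and all $i<n$,*
$$\dim H_i(S_m,\mathbb F_p)\ll \operatorname{vol}(S_m)^{\frac i{n+1}}.$$
*If $n$ and $i$ are even, $i\le \frac n2+1$ and $\Gamma$ is small enough, this is the exact order of growth.*

With complex coefficients, Matsushima's formula turns the $L^2$ version of (1) into a question about multiplicities. For the representations that produce the lower bounds above, Sarnak and Xue [SX] conjectured upper bounds with the larger exponents $r/g$ and $i/n$. Cossutta [Co] estimated the part of the cohomology that comes from theta lifts, and Cossutta and Marshall [CM] found its exact order. Our lower bounds are theirs. To bound more than the theta part, they use the surjectivity theorems of Howe and Li or of Bergeron, Millson and Moeglin [BMM]. The last of these rests on the endoscopic classification, as do the bounds for unitary groups in [MS] and [DG].

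These arguments do not see torsion classes. Calegari and Emerton [CE] related (1) to the dimension of completed homology. The vanishing theorems of Scholze [S2], Hansen and Johansson [HJ] and He [He] give codimension at least $n-i$. For $F=\mathbb Q$ this means $\beta_i\le 1-(n-i)/\dim G$, which is close to $3/4$ for Siegel varieties in low degree. With $p$ inverted, Sen theory has been applied below the middle degree by Lan and Pan [LP], and by Pan [P2], who bounds the dimension for Hilbert modular varieties. Theorems 1.1 and 1.2 show that, in the degrees indicated, all classes together, torsion and Eisenstein classes included, grow no faster than theta series.

The proof runs as follows. In Section 2 we attach to completed homology a cone $\mathrm{Ch}_i$ in the Lie algebra modulo $p$, whose dimension controls (1). In Section 3 we show that if $\xi\in\mathrm{Ch}_i$, then every member of the pencil
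$$\xi+\tau\,\mathrm{Fr}(\xi),\qquad \tau\in\overline{\mathbb F}_p,\tag{2}$$
has a fixed locus of codimension at most $i$ on the compact dual. This is a generic vanishing theorem in the spirit of Green and Lazarsfeld [GL]. It depends on a local statement, proved in Section 4, and on a bound for cohomological dimension, proved in Section 5.

The local statement starts from the geometric Sen operator of Pan [P1] and Rodríguez Camargo [RC1, RC2]. Sen theory loses a power of $p$, and so says nothing directly about $\mathbb F_p$. We show that the loss at level $m$ is only $p^{O(\log m)}$, and then reduce it to an arbitrarily small power of $p$ by raising sections to a large power.

Section 6 counts the pencils (2), and Section 7 computes the exponents. The use of the whole pencil is what makes the bounds sharp. Gains of this kind, for Banach representations with an infinitesimal character, appear in [DPS] and [So].

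## 2. Arithmetic varieties

### 2.1. Definition

From now on $G$ is simply connected and absolutely almost simple over $F$. It is compact at all real places but one, denoted $v_\infty$, where its symmetric space is hermitian of dimension $n$. We call $\mathfrak p$ *good* if:

- $F_\mathfrak p/\mathbb Q_p$ is unramified, say of degree $f$;
- $\Gamma=G(F)\cap(\mathcal G(\mathcal O_\mathfrak p)\times K^\mathfrak p)$, with $\mathcal G$ a reductive model and $K^\mathfrak p$ compact open;
- $p\ge p_0$.

The integer $p_0\ge5$ depends only on the root system and is fixed in §3.4. In particular $p$ is prime to the order of the centre and to the discriminant of the Killing form. All but finitely many primes are good, and we fix a good one.

Let $\mathfrak g=\operatorname{Lie}\mathcal G$, with a $\mathbb Z_p$-basis $e_1,\dots,e_D$, and let $K_m=\exp(p^m\mathfrak g)$. By strong approximation $S_m\to S_1$ is Galois with group $K_1/K_m$. The map
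$$\lambda_m:K_m\to\mathfrak g,\qquad \lambda_m(\kappa)=p^{-m}\log\kappa,$$
is additive modulo $p^m$.

Our bounds increase with $i$. By the Hochschild–Serre spectral sequence we may therefore shrink $K^\mathfrak p$. We assume that $\Gamma$ is torsion free and that $S_1$ is finite étale over a component of a Shimura variety of neat level for the adjoint group.

### 2.2. The exponent

The compact dual $\mathrm{Fl}$ parametrizes parabolic subalgebras $\mathfrak q_x$, with nilradical $\mathfrak n_x$, of the complex simple Lie algebra $\mathfrak g_\mathbb C$ of $G$. Put
$$\mathrm{Fl}^\xi=\{x:\xi\in\mathfrak q_x\},\qquad Z_i=\{\xi:\dim \mathrm{Fl}^\xi\ge n-i\},\qquad d(\xi)=\tfrac12\operatorname{rank}\operatorname{ad}\xi .$$
The $Z_i$ form an increasing sequence of closed $G$-stable cones. These definitions also make sense over $k=\overline{\mathbb F}_p$.

For $\xi\in\mathfrak g_\mathbb C$, let $L$ be the centralizer of its semisimple part, $\mathfrak z$ the centre of $\operatorname{Lie}L$, and $W_L=N(L)/L$. Let $h(\xi)$ be the least sum of the degrees of a homogeneous system of parameters of $\mathbb C[\mathfrak z]^{W_L}$. If $W_L$ is a reflection group, this is $\dim\mathfrak z$ plus the number of reflections. We set
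$$R_i=\max_{\xi\in Z_i}\big(d(\xi)+h(\xi)\big).$$

### 2.3. Completed homology

The groups $\widetilde H_i=\varprojlim H_i(S_m,\mathbb F_p)$ are the homology of a finite complex of finite free modules over $\Lambda_m=\mathbb F_p[[K_m]]$, for any $m\ge1$. Filter $\Lambda_m$ by the powers of its maximal ideal $\mathfrak m$. The graded ring is $\mathbb F_p[Y_1,\dots,Y_D]$, where $Y_\alpha$ is the symbol of $\exp(p^me_\alpha)-1$. Let $\mathrm{Ch}_i\subset\mathfrak g^*\otimes_{\mathbb Z_p}k$ be the support of $\operatorname{gr}\widetilde H_i$ for a good filtration.

The Killing form identifies $\mathfrak g^*\otimes k$ with $\bigoplus_\sigma\mathfrak g_{\sigma,k}$, where $\sigma$ runs over the $f$ embeddings of $F_\mathfrak p$ in $\mathbb C_p$. Let $\mathrm{Fr}$ raise the coordinates $Y_\alpha$ to the power $p$. It is a semilinear automorphism of Lie algebras, permutes the summands, and preserves $\mathrm{Ch}_i$.

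**Lemma 2.1.** *The cone $\mathrm{Ch}_i$ does not depend on $m$. If $\dim\mathrm{Ch}_b\le R$ for all $b\le i$, then $\dim H_i(S_m,\mathbb F_p)\ll p^{mR}$.*

*Proof.* Put $q=p^{m-1}$. Keeping every $q$-th step of a good filtration over $\Lambda_1$ gives a good filtration over $\Lambda_m$. The new graded module has a finite filtration whose graded is the old one, with $Y_\alpha$ acting as $Y_\alpha^q$. Its support is thus $\mathrm{Fr}^{m-1}\mathrm{Ch}_i=\mathrm{Ch}_i$.

The dimension of $H_a(K_m,\widetilde H_b)$ is at most that of the Koszul homology of $Y_1^q,\dots,Y_D^q$ on the graded module over $\Lambda_1$. This is $O(q^{\dim \mathrm{Ch}_b})$ by [Se]. We conclude with the spectral sequence $H_a(K_m,\widetilde H_b)\Rightarrow H_{a+b}(S_m,\mathbb F_p)$. ∎

## 3. Use of Sen theory

### 3.1. Recollections

Fix an embedding $\sigma$, and an isomorphism $\mathbb C\simeq\mathbb C_p$ carrying $v_\infty$ to $\sigma|_F$. We view our varieties as adic spaces over $\mathbb C_p$, with $|p|=1/p$. Limits, products and étale cohomology are those of diamonds [S3]. The sign $\approx$ denotes an almost isomorphism.

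Let $\bar S_1$ be a smooth projective toroidal compactification whose boundary $\partial$ has strict normal crossings. We take it to dominate one of the adjoint Shimura variety. Let $\bar S_m$ be its normalization in $S_m$. The pull-back $\omega$ of $\Omega^n_{\bar S_1}(\log\partial)$ is semiample and defines the map $\bar S_m\to S_m^*$ to the minimal compactification. We write $j_!$ for extension by zero across the boundary.

A *chart* is an affinoid $U\subset\bar S_1$ with a map $(t_1,\dots,t_n)$ to the unit polydisc, composed of rational embeddings and finite étale maps, such that $U\cap\partial=\{t_1\cdots t_n=0\}$. Charts cover $\bar S_1$. Let $U^{(b)}$ be obtained by adjoining the $t_i^{1/p^b}$, and let $U_m^{(b)}$ be the normalization of its pull-back to $\bar S_m$. For $b\ge m$ this is finite étale over $U^{(b)}$, by Abhyankar's lemma. The limit $U_\infty^{(\infty)}$ is therefore affinoid perfectoid. Its ring $B_U$ carries an action of $K_1\times\Delta$, where $\Delta\simeq\mathbb Z_p^n$ has the usual generators $\gamma_1,\dots,\gamma_n$.

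Let $\pi:\bar S_\infty\to \mathrm{Fl}$ be the Hodge–Tate period map, $\mathrm{Fl}$ being the flag variety of the factor $\mathfrak g_\sigma$. Let $V=\mathfrak g[1/p]$ be the adjoint representation.

**Theorem 3.1 (Rodríguez Camargo).** *There exist $\Phi\in\mathrm{GL}(V\otimes B_U)$ and $\theta_1,\dots,\theta_n\in\mathfrak g\otimes B_U^\Delta$, with entries locally analytic for $K_1\times\Delta$, such that:*

- *$\kappa(\Phi)=\kappa^{-1}\Phi$ for $\kappa$ in an open subgroup of $K_1$, where on the left $\kappa$ acts on the entries;*
- *the derivative of $\Phi$ along $\gamma_i$ is $-\theta_i\Phi$;*
- *at every point $x$, the $\theta_i(x)$ form a basis of $\mathfrak n_{\pi(x)}$.*

The columns of $\Phi$ are a basis of the Sen module; see [BC, §3] and [RC1, §2]. The last two properties are [RC1, Theorem 3.3.4] and [RC2, Theorem 1.1.4]. The functoriality in the former lets us pass from the adjoint Shimura variety to $\bar S_1$ and to the factor at $\mathfrak p$.

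Since $K_1$ acts trivially on $\mathrm{Fl}_k$, reduction of $\pi$ gives a continuous map $\bar\pi:|\bar S_m|\to|\mathrm{Fl}_k|$ for every $m\ge1$. We send $\mathrm{Fl}_k$ to $\mathbb P(\wedge^n\mathfrak g_{\sigma,k})$ by $x\mapsto\wedge^n\mathfrak n_x$. A form $s$ of positive degree on this projective space defines a quasi-compact open set $\bar S_m[s]=\bar\pi^{-1}\{s\ne0\}$.

We also need the following consequence of [BS, Remark 7.5] and almost purity.

**(P)** *On an affinoid perfectoid space, let $j$ be the complement of a Zariski closed subspace, whose ideal has unit ball $I^\circ$. Then $R\Gamma(j_!\mathcal O^+/p^N)\approx I^\circ/p^N$. After a twist by a character of the group of a finite étale Galois cover, the cohomology is still almost concentrated in degree $0$, and is given by the corresponding eigenvectors on the cover.*

### 3.2. A family of characters

Fix $\tau\in k^\times$ and let $m$ be large. Put $c=\lfloor\sqrt m\rfloor$ and $e=p^c(p-1)$, and choose $\varpi\in\mathbb C_p$ with $\varpi^e=p[\tau]$. For a non-zero $\varphi\in k[Y]$, let $\mathbf D$ be the locus $|\varphi|=1$ in the perfectoid polydisc with coordinates $Y_\alpha^{1/p^\infty}$. Then
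$$\mathcal O^+(\mathbf D)/p\approx\mathcal W:=(\mathcal O_{\mathbb C_p}/p)[Y^{1/p^\infty}][1/\varphi].$$
For $\kappa\in K_m$ set
$$\chi(\kappa)=\prod_\alpha(1+\varpi Y_\alpha)^{\lambda_m(\kappa)_\alpha}.$$
As $(1+\varpi Y_\alpha)^{p^m}\equiv1 \bmod p^{m-c}$, this is a character modulo $p^{m-c}$.

The series $\log(1+\varpi Y_\alpha)$ has exactly two terms of least valuation, those of degrees $p^c$ and $p^{c+1}$. Hence
$$\log(1+\varpi Y_\alpha)=p^{-c}\varpi^{p^c}\eta_\alpha,\qquad \bar\eta_\alpha=Y_\alpha^{p^c}+\tau Y_\alpha^{p^{c+1}},\tag{3}$$
where $\eta\in\mathfrak g^*\otimes\mathcal O^+(\mathbf D)$ and the bar denotes reduction to $k$. This is the origin of the pencil (2).

**Lemma 3.2.** *If $\varphi$ does not vanish identically on $\mathrm{Ch}_i$, then $H_i(S_m,\mathcal W(\chi))$ is not killed by $p^{1/2}$.*

*Proof.* Consider the noetherian Rees ring $\widetilde\Lambda=\bigoplus_{\nu\in\mathbb Z}\mathfrak m^\nu u^{-\nu}$ of $\Lambda_m$, and lift $Y_\alpha$ to $(\exp(p^me_\alpha)-1)/u$. Commutators in $K_m$ are $p^m$-th powers, so the $Y_\alpha$ commute modulo $u^{p^m-2}$. Therefore
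$$\widetilde\Lambda/u^e=(\mathbb F_p[u]/u^e)[Y].$$
The map $\widetilde\Lambda/u^e\to\mathcal W$ given by $u\mapsto\varpi$ is flat and induces $\chi$ on $K_m$.

The image $Q$ of $H_i(S_m,\widetilde\Lambda)$ in $\widetilde H_i[u^{\pm1}]$ is the Rees module of a good filtration, and $Q/u^e$ is a subquotient of $H_i(S_m,\widetilde\Lambda/u^e)$. By flatness, $Q/u^e\otimes\mathcal W$ is a subquotient of $H_i(S_m,\mathcal W(\chi))$. Its multiple by $\varpi^{e-1}$ is isomorphic to $\operatorname{gr}\widetilde H_i\otimes_{\mathbb F_p[Y]}\mathcal W/\varpi$, which is non-zero by hypothesis. ∎

Let $\mathcal M=j_!(\mathcal O^+/p)(\chi)$, a sheaf on $\bar S_m\times\mathbf D$. We take its sections to satisfy $\kappa v=\chi(\kappa)v$. The opposite convention only changes the sign of $\eta$.

**Lemma 3.3.** $H_i(S_m,\mathcal W(\chi))\approx H^{2n-i}(\bar S_m\times\mathbf D,\mathcal M)$.

*Proof.* By Poincaré duality the left side is $H_c^{2n-i}(S_m,\mathcal W(\chi))$, which maps to the right side. Filtering by powers of $\varpi$ reduces us to the constant coefficients $\mathcal W/\varpi$. The derived direct image of $\mathcal O^+/\varpi$ from $\bar S_m\times\mathbf D$ to $\bar S_m$ is almost $\mathcal O^+/\varpi\otimes\mathcal W/\varpi$, as one checks on affinoid perfectoids. What remains is the primitive comparison theorem for $j_!\mathbb F_p$ on $\bar S_m$ [S1, Theorem 3.13]. ∎

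### 3.3. Upper bound for the cone $\mathrm{Ch}_i$

Let $\mathfrak n^+=\pi^*\mathfrak n\cap(\mathfrak g\otimes\mathcal O^+)$. The locus where $\eta$ takes a unit value on $\mathfrak n^+$ is open and $K_1$-stable. Let $\Omega$ be its image in $\bar S_m\times\mathbf D$.

**Theorem 3.4.** *Let $W\subset\bar S_1$ be a quasi-compact open set and let $\delta>0$. For $m$ large, and for every $\varphi$, the cohomology of $\mathcal M$ on the part of $\Omega$ above $W$ is killed by $p^\delta$.*

**Proposition 3.5.** *For $m$ large and $a>n$, we have $H^a(\bar S_m[s]\times\mathbf D,\mathcal M)\approx0$.*

These are proved in Sections 4 and 5. They imply the following.

**Theorem 3.6.** *Let $i<n$ and $\xi\in\mathrm{Ch}_i$. Then $(\xi+\tau\,\mathrm{Fr}\,\xi)_\sigma\in Z_i$ for all $\sigma$ and all $\tau\in k$.*

*Proof.* Since $Z_i$ is closed we may take $\tau\ne0$. Suppose the assertion fails for $\sigma$ and $\tau$, and use these in §§3.1–3.2. The fixed locus of $(\xi+\tau\mathrm{Fr}\,\xi)_\sigma$ has dimension less than $n-i$. Choose forms $s_1,\dots,s_{n-i}$ with no common zero on it. They do not depend on $m$.

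The point $Y_0=\mathrm{Fr}^{-c}\xi$ lies in $\mathrm{Ch}_i$, and $\bar\eta(Y_0)=\xi+\tau\mathrm{Fr}\,\xi$ by (3). As $\mathrm{Fl}$ is proper, there is $\varphi$ with $\varphi(Y_0)\neq0$ such that the $s_b$ have no common zero on the fixed locus of $\bar\eta(Y)_\sigma$ whenever $\varphi(Y)\ne0$. Since $\mathfrak q_x=\mathfrak n_x^\perp$, the space $\bar S_m\times\mathbf D$ is covered by $\Omega$ and
$$\Omega'=\bigcup_b\bar S_m[s_b]\times\mathbf D.$$

Proposition 3.5, applied to products of the $s_b$, and the Čech spectral sequence give $H^{2n-i}(\Omega',\mathcal M)\approx0$. Theorem 3.4 applies to $\Omega$ and to $\Omega\cap\Omega'$. By Mayer–Vietoris, $H^{2n-i}(\bar S_m\times\mathbf D,\mathcal M)$ is killed by $p^{1/3}$ for $m$ large. This contradicts Lemmas 3.2 and 3.3. ∎

### 3.4. Statement of the main theorem

The next proposition is proved in Section 6.

**Proposition 3.7.** *Let $\mathcal P\subset\mathfrak g_\mathbb C^2$ be irreducible, locally closed and $G$-stable. Assume that $\xi+\tau\xi'\in Z_i$ for all $(\xi,\xi')\in\mathcal P$ and all $\tau\in\mathbb C$. Then at a general point, the fibre of $(\xi,\xi')\mapsto\xi'$ has dimension at most $R_i+d(\xi)-d(\xi')$.*

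**Theorem 3.8.** *For $\mathfrak p$ good and $i<n$, we have $\dim\mathrm{Ch}_i\le fR_i$ and*
$$\dim H_i(S_m,\mathbb F_p)\ll (N\mathfrak p)^{mR_i}\asymp\operatorname{vol}(S_m)^{R_i/\dim G}.$$

*Proof.* Consider the variety of pairs $(\xi,\xi')$ whose pencil lies in $Z_i$. By Proposition 3.7, generic smoothness and noetherian induction, it has a finite partition over $\overline{\mathbb Q}$ into smooth $G$-stable strata with the following property. On each stratum, $d(\xi)$ and $d(\xi')$ are constant, and the tangent vectors of the form $(v,0)$ at any point form a space of dimension at most $R_i+d(\xi)-d(\xi')$. The partition and this property spread out to all large characteristics. We choose $p_0$ accordingly.

Let $T$ be an irreducible component of $\mathrm{Ch}_i$, with its reduced structure. By Theorem 3.6, on a dense smooth open subset of $T$ each map $\xi\mapsto(\xi_\sigma,(\mathrm{Fr}\,\xi)_\sigma)$ lands in a single stratum. Its differential is $v\mapsto(v_\sigma,0)$, because $\mathrm{Fr}$ has zero differential. Hence
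$$\dim T\le\sum_\sigma\big(R_i+d(\xi_\sigma)-d((\mathrm{Fr}\,\xi)_\sigma)\big)=fR_i.$$
The equality holds because $\mathrm{Fr}$ permutes the factors and preserves $d$. Lemma 2.1 finishes the proof. ∎

We do not claim that $R_i$ is always optimal, and for the symplectic group we use a finer count. The following is proved in Section 7.

**Proposition 3.9.**

1. *For $\mathrm{SO}(n,2)$ with $n\ge3$ and $i<n$, we have $R_i\le(n+2)i/2$.*
2. *For $\mathrm{Sp}_{2g}$, if $2r<g$ and $i<(r+1)(g-r)$, the elements of $Z_i$ have rank at most $2r$.*
3. *Let $\mathcal P$ be an irreducible $\mathrm{GL}_N$-stable variety of pairs $(\xi,\xi')$ of quadratic forms on $\mathbb C^N$. Assume that $\operatorname{rank}\xi=\operatorname{rank}\xi'$ and that $\operatorname{rank}(\xi+\tau\xi')\le2r<N$ for all $\tau$. Then the fibres of $(\xi,\xi')\mapsto\xi'$ have dimension at most $Nr$ at a general point.*

*Proof of Theorems 1.1 and 1.2.* In the orthogonal case $\dim G=(n+1)(n+2)/2$, so the upper bound follows from part 1 and Theorem 3.8.

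In the symplectic case $f=1$, and we identify $\mathfrak{sp}_{2g}$ with quadratic forms in $N=2g$ variables. Part 2 remains true in large characteristic, and $\xi$ and $\mathrm{Fr}\,\xi$ have the same rank. The proof of Theorem 3.8, with part 3 in place of Proposition 3.7, gives $\dim\mathrm{Ch}_i\le2gr$.

The lower bounds hold already with complex coefficients. For $n$ even and $4r\le n+2$, theta lifts from $\mathrm{Sp}_{2r}$ contribute $\gg(N\mathfrak p)^{(n+2)rm}$ classes in degree $2r$, for a suitable level prime to $\mathfrak p$ [CM, Theorem 1]. For $\mathrm{Sp}_{2g}$ and $M$ as stated, there are $\gg p^{2grm}$ independent holomorphic forms of degree $r(2g-r+1)/2$ [CM, Corollary 2]. They extend to a smooth compactification [FP], and so inject into the cohomology of $S_m$ by Hodge theory. This degree is less than $(r+1)(g-r)$ exactly when $r(r+3)<2g$. ∎

In the sharp case of Theorem 1.2, Lemma 2.1 also shows that the Iwasawa module $\widetilde H_i$ has dimension exactly $f(n+2)i/2$.

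## 4. Proof of the local vanishing theorem

We prove Theorem 3.4. The letter $C$ denotes constants independent of $m$ and $\varphi$, and we assume $\delta<1$.

### 4.1. Reduction of the problem

Cover $W$ by finitely many charts over which $\mathfrak n^+$ is free. The vectors $\nu$ of a basis are combinations of the $\theta_i$ with bounded coefficients. Over a chart, $\Omega$ is therefore the union of the sets
$$\{|\langle\eta,\nu\rangle|\ge1,\ |\langle\eta,p^{-C}\theta_i\rangle|\ge1\}.$$
An intersection of charts is a finite union of rational subsets of one of them, and these are again charts. We can thus apply Čech spectral sequences whose size is independent of $m$. It suffices to treat the image in $\bar S_m\times\mathbf D$ of
$$E=\{|\langle\eta,\nu\rangle|\ge1\text{ for all }\nu\in\Sigma\}\subset U_\infty^{(\infty)}\times\mathbf D,$$
where $\Sigma\subset\mathfrak g\otimes B_U^\Delta$ is a fixed finite set containing a scalar multiple of $\theta:=\theta_1$. Put $\gamma=\gamma_1$.

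The rational subset $E$ is unchanged if the elements of $\Sigma$ are replaced by close approximations defined at a fixed finite level. For $m$ large it is stable under $K_m\times\Delta$. Let $B$ be its ring of functions, with the spectral norm, which is power-multiplicative. The ideal $I$ of the boundary is the closure of the ideal generated by the $(t_1\cdots t_n)^{1/p^b}$.

For $l\ge m$ and a character $\psi:K_l\to(\mathcal O^+(\mathbf D)/p^N)^\times$, put
$$\mathcal L_N(\psi)=\{v\in I^\circ/p^N:\ \kappa v=\psi(\kappa)v\text{ for all }\kappa\in K_l\}.$$
The sheaf $\mathcal M$ vanishes on the boundary, and away from the boundary the Kummer tower is a $\Delta$-torsor. By (P), the cohomology to be studied is almost $H^*(\Delta,\mathcal L_1(\chi))$. As $\delta$ is arbitrary, it is enough to prove:

**Proposition 4.1.** *For $m$ large, the kernel and cokernel of $\gamma-1$ on $\mathcal L_1(\chi)$ are killed by $p^{2\delta}$.*

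### 4.2. Tate's decomposition, uniformly in the level

**Lemma 4.2.** *For $m$ large and $l\ge m$ there is an integer $a$, with $l\le a\le l+\log_2l+C$, having the following property. Put $y=\gamma^{p^a}$ and $A=B^{K_l}$. Then $A$ is the completed direct sum of the eigenspaces $A_\zeta$ of $y$, for $\zeta\in\mu_{p^\infty}$. The projections have norm at most $p$ and preserve $I\cap A$.*

*Proof.* Let $x$ be a $\mathbb C_p$-point of $U\smallsetminus\partial$. Consider the disc
$$|t_1/t_1(x)-1|\le p^{-\rho},\qquad t_i=t_i(x)\ \ (i>1).$$
By the implicit function theorem, it lifts to $U$ through $x$ once $\rho$ exceeds a constant independent of $x$.

Suppose that $S_b\to S_1$ splits over this disc, and let $b\le b'\le2b$. The group $K_b/K_{b'}$ is abelian of exponent $p^{b'-b}$. On each sheet, the cover $S_{b'}$ is thus obtained by extracting $p^{b'-b}$-th roots of units. If we increase $\rho$ by $b'-b+1$, every unit becomes a constant times a function congruent to $1$ modulo $p^{b'-b+1}$, and so has such a root. After $\lceil\log_2l\rceil$ steps we find $a$ as stated such that $S_l$ splits over the disc with $\rho=a+1$, for every $x$.

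For $b\ge a$ put $r_b=p^{-p^{a-b}}$. Through any point of $E$ off the boundary, take the disc of relative radius $r_b$ in the coordinate $t_1^{1/p^b}$, all other coordinates being fixed. It maps into the disc above, so it lifts to level $l$. For $m$ large the lift stays in $E$. Indeed, the approximations of $\Sigma$ are bounded on discs of a fixed radius, and so vary by less than $1$ on this much smaller one.

Write $s=t_1^{1/p^{b+1}}$ and $w=s/s(x)-1$. The map from the disc of index $b+1$ to that of index $b$ is $w\mapsto(1+w)^p-1$, whose dominant term is $w^p$. Hence $1,w,\dots,w^{p-1}$ is an orthogonal basis of the functions on the first disc over those on the second. If a function is written $v=\sum_{i<p}v_is^i$, with the $v_i$ coming from the second disc, it follows that
$$|v_is^i|\le r_{b+1}^{-(p-1)}|v|$$
on the disc. The product of these factors over all $b\ge a$ is $p$.

At finite level, points off the boundary compute the norm. Every function of finite level in $A$ is therefore a finite sum of eigenvectors of $y$, each of norm at most $p$ times its own. Such functions are dense. The last assertion holds because the generators of $I$ are eigenvectors of $y$. ∎

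We record a consequence. If $v\in B$ is moved by at most $\epsilon$ under $K_l$ and under $y$, then
$$\operatorname{dist}(v,A_1)\le p^3\epsilon.\tag{4}$$
Indeed, $v$ is within $p\epsilon$ of $A$ by almost purity, and $|\zeta-1|\ge1/p$ for $\zeta\ne1$.

### 4.3. Small characters

**Lemma 4.3.** *There is $z\in\mathfrak g\otimes B$ with $|z|\le p^C$ such that, modulo $p^{l-C}$,*
$$\kappa(z)\equiv z+\lambda_l(\kappa)\quad(\kappa\in K_l),\qquad y(z)\equiv z+p^{a-l}\theta .$$

*Proof.* By Theorem 3.1,
$$\kappa(\Phi)\equiv(1-p^l\lambda_l(\kappa))\Phi,\qquad y(\Phi)\equiv(1-p^a\theta)\Phi\pmod{p^{2l-C}}.$$
By (4) there is a matrix $\Phi_0$ with entries in $A_1$ congruent to $\Phi$ modulo $p^{l-C}$. Take for $z$ the image of $p^{-l}(1-\Phi\Phi_0^{-1})$ under a linear projection $\operatorname{End}V\to\mathfrak g[1/p]$. ∎

Fix a large integer $C_1$ and set
$$J=c+C_1,\qquad u=p^J\log(1+\varpi Y)=p^{C_1}\varpi^{p^c}\eta,\qquad \psi_l(\kappa)=\exp\langle u,\lambda_l(\kappa)\rangle .$$
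Note that $|\varpi^{p^c}|=p^{-1/(p-1)}$. We shall use two cases:
$$\psi_m=\chi^{p^J},\qquad \psi_{m+J}=\chi|_{K_{m+J}}.$$

**Lemma 4.4.** *There is an integer $L\le\log_2m+C$ such that, for $m\le l\le2m$ and $N\le m/2$, the kernel and cokernel of $y-1$ on $\mathcal L_N(\psi_l)$ are killed by $p^L$.*

*Proof.* For $C_1$ large, $\exp\langle u,z\rangle$ is a unit of $B^\circ$. By Lemma 4.3 and (P), multiplication by this unit gives $(I\cap A)^\circ/p^N\approx\mathcal L_N(\psi_l)$. It transforms $y$ into $\mu y$, where
$$\mu=\exp\big(p^{a-l}\langle u,\theta\rangle\big).$$
By (4) we may replace $\theta$, modulo $p^{l-C}$, by an element of $\mathfrak g\otimes A_1$. Then $\mu\in A_1$ and $|\mu-1|\le p^{-2}$. Since $|\langle\eta,\theta\rangle|\ge p^{-C}$ everywhere on $E$, the element $\mu-1$ is invertible, with inverse of norm at most $p^{a-l+C}$.

The operator $\mu y-1$ acts on $A_\zeta$ as multiplication by $\mu\zeta-1$. By Lemma 4.2 it is bijective on $I\cap A$, with inverse of norm at most $p^{a-l+C}$. The lemma follows. ∎

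### 4.4. Conclusion

We now remove the loss $p^L$, using that $L=O(\log m)$ while $J\sim\sqrt m$.

**Lemma 4.5.** *Let $m$ be large. If $v\in I$ is non-zero and $|\kappa v-\chi(\kappa)v|\le p^{-J}|v|$ for all $\kappa\in K_m$, then $|\gamma v-v|>p^{-\delta}|v|$.*

*Proof.* Normalize $|v|=1$ and suppose that $\gamma v\equiv v\bmod p^\delta$. Raising a congruence modulo $p^t$ to the power $p$ gives one modulo $p^{\min(pt,t+1)}$. So $w=v^{p^J}$ is fixed by $\gamma$ modulo $p^N$, where $N=J-C_\delta$ and the integer $C_\delta\ge0$ depends only on $\delta$. Moreover $w$ defines an element of $\mathcal L_N(\psi_m)$. Lemma 4.4 with $l=m$ gives $|w|\le p^{L-N}<1$. But $|w|=|v|^{p^J}=1$. ∎

*Proof of Proposition 4.1.* Put $N=\lfloor m/2\rfloor$. By (P), the map $\mathcal L_N(\chi)\to\mathcal L_1(\chi)$ is almost surjective. So we consider $w\in I^\circ$ representing an element of $\mathcal L_N(\chi)$.

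Suppose first that $\gamma w\equiv w\bmod p$. If $|w|>p^{\delta-1}$, Lemma 4.5 applies to $w$ and gives a contradiction. Thus $p^\delta w\equiv0\bmod p$, which settles the kernel.

For the cokernel, apply Lemma 4.4 with $l=m+J$. There is $v_0\in\mathcal L_N(\chi|_{K_l})$ with $(y-1)v_0=p^Lw$. For $\kappa\in K_m$, the element $\kappa v_0-\chi(\kappa)v_0$ lies in $\mathcal L_N(\chi|_{K_l})$ and is killed by $y-1$. It is therefore killed by $p^L$. Let $v\in I^\circ$ lift $(1+\gamma+\dots+\gamma^{p^a-1})v_0$. Then
$$(\gamma-1)v\equiv p^Lw\pmod{p^N},\qquad \kappa v\equiv\chi(\kappa)v\pmod{p^{N-L}}.$$
As $N-2L\ge J$, Lemma 4.5 rules out $|v|>p^{\delta-L}$. Hence $p^{\delta-L}v$ lies in $I^\circ$. It defines an element of $\mathcal L_1(\chi)$ whose image under $\gamma-1$ is $p^\delta w$. ∎

## 5. Proof of Proposition 3.5

### 5.1. A formal model

For varieties of Hodge type, statements like the next one go back to Scholze [S2] and to Pilloni and Stroh [PS]. To treat all types we use a theorem of Witaszek [W, Theorem 1.2]: a line bundle on a proper scheme over the ring of integers of a $p$-adic field is semiample if it is semiample on both fibres.

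**Lemma 5.1.** *For $m$ large, $\bar S_m[s]$ is the inverse image of an affinoid open subset of $S_m^*$.*

*Proof.* The coordinates of $\theta_1\wedge\dots\wedge\theta_n$, in a basis of the lattice $\wedge^n\mathfrak g_\sigma$, glue to sections $\Theta_b$ generating $\omega$ on $\bar S_\infty$. They define the map $x\mapsto\wedge^n\mathfrak n_{\pi(x)}$. On a chart they are fixed by $\Delta$, and the amount by which $K_m$ moves them tends to $0$.

By Ax's lemma [Ax], an element of the completed algebraic closure of a complete field which is moved by at most $\epsilon$ under the Galois group lies within $p^2\epsilon$ of that field. Apply this to the completed residue field of each point of $\bar S_m$, and lift to a neighbourhood of the point. For $m$ large we obtain, locally on $\bar S_m$, sections of $\omega$ that differ from the $\Theta_b$ by at most $|p|\max_b|\Theta_b|$. They span an invertible $\mathcal O^+$-lattice $\omega^+$, and glue to global sections generating $\omega^+/p$.

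These finitely many data may be taken over a finite extension of $\mathbb Q_p$. By Raynaud's theory and formal GAGA, they come from a normal projective model $\mathfrak X$ of $\bar S_m$, a line bundle extending $\omega$, and sections generating it on the special fibre $\mathfrak X_0$. Witaszek's theorem shows that this line bundle is semiample. Let $\mathfrak X\to\mathfrak X^*$ be the associated contraction. Its generic fibre is $\bar S_m\to S_m^*$.

Let $\mathfrak X_0\to\mathfrak Y\to\mathfrak X_0^*$ be the Stein factorization. The second map is a finite universal homeomorphism. Our sections define a finite map from $\mathfrak Y$ to projective space, so the locus $s\neq0$ is affine in $\mathfrak Y$. Its image in $\mathfrak X_0^*$ is then an affine open set, and the tube of that set is the required affinoid. ∎

### 5.2. Conclusion

Let $T\subset S_m^*$ be this affinoid. Filtering by powers of $\varpi$, we replace $\mathcal M$ by $j_!\mathcal O^+/\varpi$. The map $\bar S_m\to S_m^*$ is proper and is an isomorphism off the boundary, so we may compute on $T\times\mathbf D$.

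Noether normalization gives a finite map from $T$ to the polydisc $|t_i-1|\le|p|$, $1\le i\le n$. Extracting the $p$-power roots of the $t_i$ gives an affinoid perfectoid $\mathbb Z_p^n$-torsor over this polydisc. Its pull-back to $T$ is, as a diamond, affinoid perfectoid by [BS, Theorem 10.11]; see also [HJ, §5]. So is the product of this pull-back with $\mathbf D$. By (P) our sheaf has almost no higher cohomology there. Since $\mathbb Z_p^n$ has cohomological dimension $n$, the proposition follows. ∎

## 6. Pencils in the Lie algebra

In this section everything is over $\mathbb C$.

### 6.1. Pencils with fixed invariants

The argument is modelled on the isotropy of the global nilpotent cone [Gi]. For pencils of nilpotent elements, compare the nilpotent bicone of Charbonnel and Moreau [ChM].

**Lemma 6.1.** *Let $\mathcal P\subset\mathfrak g_\mathbb C^2$ be irreducible, locally closed and $G$-stable. Suppose that for every invariant polynomial $P$, the polynomial $P(\xi+\tau\xi')\in\mathbb C[\tau]$ is the same at all points of $\mathcal P$. Then, for general $(\xi,\xi')$ and $\tau$,*
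$$\dim\mathcal P\le d(\xi)+d(\xi')+d(\xi+\tau\xi').$$

*Proof.* Only finitely many orbits have given invariants. So for each $\tau$, the map $(\xi,\xi')\mapsto\xi+\tau\xi'$ sends a dense open subset of $\mathcal P$ into one orbit $O_\tau$. Let $\omega_\tau$ be the pull-back of its Kirillov form. Define $O_\infty$ and $\omega_\infty$ in the same way from $\xi'$. We claim that
$$\omega_\tau=\omega_0+\tau\omega_\infty.\tag{5}$$
Granting this, a dense open subset of $\mathcal P$ embeds in $O_0\times O_\infty\times O_\tau$ and is isotropic for the symplectic form with weights $(1,\tau,-1)$. This proves the lemma.

Let $\mathfrak t+\mathfrak u$ be the Lie algebra of a Borel subgroup $B$. For $x\in\mathfrak t$, the twisted cotangent bundle $M_x=G\times^B(x+\mathfrak u)$ carries the two-form whose pull-back to $G\times(x+\mathfrak u)$ is $\mathrm d\langle X,g^{-1}\mathrm dg\rangle$. This form depends algebraically on $x$ and is homogeneous of degree one. If a variety maps to $M_x$ and its image in $\mathfrak g_\mathbb C$ lies in one orbit $O$, then this form and the Kirillov form have the same pull-back. Indeed, their difference comes from the Kirillov form on $O\cap(x+\mathfrak u)$, which is isotropic [CG, Theorem 3.3.7].

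Choose a smooth projective curve $\mathcal C$ over the $\tau$-line, and a rational map $x:\mathcal C\to\mathfrak t$ with the same invariants as $\xi+\tau\xi'$. Then $x$ is regular where $\tau\ne\infty$, and $x/\tau$ is regular where $\tau\neq0$. Over the field $\overline{\mathbb C(\mathcal P)}(\mathcal C)$, connected linear groups have trivial $H^1$, by Steinberg's theorem. So over this field the semisimple part of $\xi+\tau\xi'$ is conjugate to $x$, and $\xi+\tau\xi'$ is conjugate to an element of $x+\mathfrak u$.

As $G/B$ is proper, after replacing $\mathcal P$ by an open subset of a finite cover we obtain a morphism $\mathcal P\times\mathcal C\to G/B$. For $z\in\mathcal C$ with $\tau(z)\neq\infty$, it lifts $\xi+\tau(z)\xi'$ to a map $\mathcal P\to M_{x(z)}$. Near $\tau=\infty$, it lifts $\xi'+\tau^{-1}\xi$ to $M_{x/\tau}$. Thus $\omega_\tau$ is regular in $\tau\in\mathbb C$, and $\tau^{-1}\omega_\tau$ extends to infinity with value $\omega_\infty$. This gives (5). ∎

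### 6.2. Proof of Proposition 3.7

Let $\zeta=\xi+\tau\xi'$ be a general member of a general pencil of $\mathcal P$. Apply Lemma 6.1 to the component, through a general point, of the locus where all the polynomials $P(\xi+\tau\xi')$ are fixed. On this component $\xi'$ sweeps out an orbit of dimension $2d(\xi')$. So once $\xi'$ and these polynomials are fixed, at most
$$d(\zeta)+d(\xi)-d(\xi')$$
parameters remain. Since $d(\zeta)+h(\zeta)\le R_i$, it suffices to show that the coefficients of these polynomials have transcendence degree at most $h(\zeta)$ over $\mathbb C(\xi')$.

Let $\mathbb K=\mathbb C(\mathcal P)$. Over $\overline{\mathbb K(\tau)}$, the semisimple part of $\zeta$ is conjugate to an element $x\in\mathfrak z$ with centralizer $L$, which is unique up to $W_L$. Let $Q_1,Q_2,\dots$ be a homogeneous system of parameters of $\mathbb C[\mathfrak z]^{W_L}$ whose degrees add up to $h(\zeta)$. By Galois invariance, $Q_b(x)\in\mathbb K(\tau)$.

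The coordinates of $x$ are integral over $\mathbb K[\tau]$. Those of $x/\tau$ are integral over $\mathbb K[1/\tau]$, and their values at infinity are algebraic over $\mathbb C(\xi')$. Hence $Q_b(x)$ is a polynomial in $\tau$ of degree at most $\deg Q_b$, whose coefficient in that degree is algebraic over $\mathbb C(\xi')$. There are $h(\zeta)$ other coefficients in all.

Let $\mathbb K'\subset\overline{\mathbb K}$ be the algebraic closure of the field generated by these coefficients and $\xi'$. Then $x$ is algebraic over $\mathbb K'(\tau)$, so every $P(x)=P(\xi+\tau\xi')$ lies in $\mathbb K'[\tau]$. ∎

## 7. Computation of the exponents

We prove Proposition 3.9.

### 7.1. Orthogonal case

Put $N=n+2$. The variety $\mathrm{Fl}^\xi$ consists of the isotropic eigenlines of $\xi$ in $\mathbb C^N$. Write $z$ for the dimension of the centralizer of $\xi$, so that $2d(\xi)=N(N-1)/2-z$.

For each eigenvalue, let $(\nu_b)$ be the transpose of its Jordan partition; $\nu_1$ is the dimension of the eigenspace. A pair of opposite non-zero eigenvalues contributes $\sum\nu_b^2$ to $z$. The eigenvalue $0$ contributes at least $\frac12(\sum\nu_b^2-\nu_1)$.

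If $L$ has $T_b$ factors $\mathrm{GL}_b$, counting a factor $\mathrm{SO}_2$ as $\mathrm{GL}_1$, then $W_L$ acts by signed permutations on each set of $T_b$ coordinates of $\mathfrak z$. The elementary symmetric functions of their squares give $h(\xi)\le\sum_bT_b(T_b+1)$.

An element $\xi\in Z_i$ falls in one of three cases.

*Case 1: the kernel has dimension $\mu\ge N-i$.* Put $\rho=N-\mu\le i$. Then $z\ge\frac12(\mu^2-\mu+\rho)$ and $h\le\frac\rho2(\frac\rho2+1)$. These give $2d+2h\le N\rho\le Ni$.

*Case 2: a non-zero eigenvalue has an eigenspace of dimension $\mu\ge N-1-i$.* Here $2\le\mu\le N/2$. Put $T=\lfloor N/2\rfloor-\mu$, so that $z\ge\mu^2+T$. If the corresponding factor of $L$ is the only one of its size, there are at most $T$ other linear factors. If it is not, there are at most $T$ linear factors in all. In both situations $h\le2+T(T+1)$. Therefore
$$N(N-1-\mu)-2d-2h\ \ge\ \begin{cases}(\mu-1)(N-\mu)-4&N\text{ even},\\ \mu(N-1-\mu)-4&N\text{ odd}.\end{cases}$$
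The right side is non-negative because $N\ge5$.

*Case 3: the kernel is totally isotropic of dimension $\mu\ge N-1-i$.* There is no Jordan block of size one for the eigenvalue $0$, so $\nu_2=\mu$. With $T=N/2-\mu$ we get $z\ge\mu^2-\mu/2+T$ and $h\le T(T+1)$. Therefore
$$N(N-1-\mu)-2d-2h\ge(\mu-1)(N-\mu)-\mu/2\ge0.$$

In every case $d+h\le Ni/2$, which is part 1.

### 7.2. Symplectic case

Here $\mathrm{Fl}^\xi$ consists of the $\xi$-stable Lagrangians of $V=\mathbb C^{2g}$. Let $\xi\in Z_i$ have rank $\rho\ge2r+1$, and put $B(v,w)=\langle\xi v,w\rangle$. We show that $i\ge(r+1)(g-r)$.

We first reduce to $\rho=2r+1$. A first-order deformation of a Lagrangian $\Lambda$ can move a given non-zero vector of $\Lambda$ in any direction of $V/\Lambda$. For general $\Lambda$, it follows that the radical of $B|_\Lambda$ is $\Lambda\cap\ker\xi$, and that this intersection has dimension $\max(g-\rho,0)$. Since $2r+1\le g$, the form $B$ is non-degenerate on some subspace $S\subset\Lambda$ of dimension $2r+1$. Take a cocharacter of $\mathrm{Sp}(V)$ with weight $1$ on $S$, weight $-1$ on a dual isotropic subspace, and weight $0$ on their orthogonal. As $t\to\infty$, the form $t^{-2}B(t\cdot,t\cdot)$ tends to one of rank $2r+1$, which still lies in $Z_i$.

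Now let $\rho=2r+1$ and let $\Lambda$ be stable. Its image in $V/\ker\xi$ is isotropic for $B$, of some dimension $u=r-t$ with $t\ge0$. This image determines $\Lambda\cap\xi V$, which has dimension $s=r+1+t$. Such $\Lambda$ therefore depend on at most
$$us-\tfrac12u(u+1)+\tfrac12(g-s)(g-s+1)$$
parameters. Subtracting from $g(g+1)/2$ gives $(r+1)(g-r)+t(g-2r+t)$. This proves part 2.

It remains to prove part 3. Let $\rho\le2r$ be the generic rank of a general pencil of $\mathcal P$, and let $\rho-t$ be the common rank of $\xi$ and $\xi'$. Kronecker's normal form for pencils of quadratic forms [Ga, Chapter XII] gives subspaces $V_1\subset V_2\subset\mathbb C^N$ with the following properties:

- every member of the pencil vanishes on $V_1\times V_2$;
- the induced pencil on $V_2/V_1$ is generically non-degenerate;
- the rank of each member is $2a$ plus its rank on $V_2/V_1$, where $a=\operatorname{codim}V_2$.

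Put $b=\dim V_2/V_1$, so that $\rho=2a+b$. On $V_2/V_1$ the forms $\xi$ and $\xi'$ have independent kernels of dimension $t$, so $2t\le b$.

The flag depends on $a(N-a)+b(N-a-b)$ parameters. Given the flag, each of the two forms depends on at most
$$a(N-a)+\tfrac12a(a+1)+\tfrac12b(b+1)-\tfrac12t(t+1)$$
parameters. On the other hand, $\xi'$ sweeps out all forms of rank $\rho-t$, a variety of dimension $(\rho-t)N-\frac12(\rho-t)(\rho-t-1)$. Taking the difference, the general fibre has dimension at most
$$\frac{N\rho}2-(N-\rho-1)\Big(\frac b2-t\Big)-\frac{t(t-1)}2\ \le\ Nr.\qquad ∎$$
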